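\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.75cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}

\title{Counting primitive lattices of every rank in $\Z^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $3\le k\le n-3$, we count primitive rank-$k$ lattices in $\Z^n$ of determinant at most $B$ with two explicit main terms and a remainder $O(B^{n-2+\eps})$. The exponent $n-2$ is best possible. For $k=2$ and $n\ge5$ we obtain both main terms with a remainder $O(B^{n-3/2+\eps})$.
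\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For $1\le k<n$, let $P_{k,n}(B)$ count the primitive rank-$k$ lattices $\Lambda\subset\Z^n$ with $\det(\Lambda)\le B$. Equivalently, it counts the rational points of Pl\"ucker height at most $B$ on the Grassmannian $\mathbf{Gr}(k,n)$. With $\xi(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)$, a theorem of Schmidt~\cite{Sch} reads
\begin{equation}\label{eq:schmidt}
P_{k,n}(B)=c_{k,n}B^n+O\big(B^{n-\max\{1/k,\,1/(n-k)\}}\big),\qquad
c_{k,n}=\frac1n\,\frac{\xi(2)\cdots\xi(k)}{\xi(n)\cdots\xi(n-k+1)}.
\end{equation}
Taking orthogonal lattices shows that $P_{k,n}=P_{n-k,n}$. For $k=1$ and $n\ge5$, the classical theory of lattice points in balls~\cite{Wal} gives the optimal remainder $O(B^{n-2})$. For the smallest Grassmannian that is not a projective space, Wurzinger~\cite{Wur} recently proved that
\begin{equation}\label{eq:wur}
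P_{2,4}(B)=\frac{15}{2\zeta(3)}B^4-\frac{16\log2}{\pi\zeta(3)}B^3+O(B^{14/5+\eps}).
\end{equation}

We treat all the other Grassmannians. Let $\zeta_{\Z^n}(s)$ be the meromorphic continuation of $\sum_{y\in\Z^n\setminus\{0\}}|y|^{-2s}$, and put
\[
c'_{k,n}=c_{k-1,n-1}\,\frac{\zeta_{\Z^n}\big(\frac{n-k}2\big)}{2\zeta(n-k)} .
\]
The functional equation of $\zeta_{\Z^n}$ gives $c'_{k,n}=c'_{n-k,n}$. Since $\zeta_{\Z^4}(1)=-8\log 2$, the number $c'_{2,4}$ is the second coefficient in \eqref{eq:wur}.

\begin{theorem}\label{thm:main}
Let $3\le k\le n-3$. As $B\to\infty$,
\[
P_{k,n}(B)=c_{k,n}B^n+c'_{k,n}B^{n-1}+O(B^{n-2+\eps}),
\]
and the remainder is not $o(B^{n-2})$.
\end{theorem}

\begin{theorem}\label{thm:two}
Let $n\ge5$ and $k\in\{2,n-2\}$. As $B\to\infty$,
\[
P_{k,n}(B)=c_{k,n}B^n+c'_{k,n}B^{n-1}+O(B^{n-3/2+\eps}).
\]
\end{theorem}

We do not reach the exponent $n-2$ in Theorem~\ref{thm:two}. There the count is a weighted sum of class numbers of imaginary quadratic orders, and the optimal remainder is unknown even without the weights~\cite{CI}.

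Thunder~\cite{Thu} and Kim~\cite{Kim} extended \eqref{eq:schmidt} to twisted heights, with the same exponent. Kim also records a prediction of Franke, Manin and Tschinkel~\cite{FMT}, which for Grassmannians asks for the saving $1/k+1/(n-k)$. Both theorems go beyond it. The height zeta function is an Eisenstein series whose poles and residues were determined by Arakawa~\cite{Ara}. The term $c'_{k,n}B^{n-1}$ is therefore already visible in smoothly weighted counts, and the difficulty lies in the sharp cut-off. Applied directly to this series with $2\le k\le n/2$, Landau's method~\cite{CN} gives the remainder $O(B^{n-2n/(kn+1)+\eps})$. This is always larger than the secondary term, and the saving tends to zero as $k$ grows.

The proof of \eqref{eq:wur} starts from an exact formula for the fixed-determinant count. In general we use the following substitute. We regard $\Z^n$ as a point of its genus, and filter the functions on the genus by the degree in which their Siegel theta series first becomes non-zero, as in Rallis's tower~\cite{Ral}. For the constant function, the mass formula gives a sum of two Euler products. This phenomenon is familiar from work of Ibukiyama and Saito~\cite{IS} and of Borovoi and Rudnick~\cite{BR}. For degrees one and two, the Siegel--Weil formula leads to a Rankin--Selberg integral, a relative of B\"ocherer's formula~\cite{Boe} for Klingen--Eisenstein series (see also~\cite{IK}). We expand this integral in Gauss sums. All higher degrees are handled at once by a mean-square estimate.

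\subsection*{Definitions and notation}
From now on $n\ge5$ and $2\le k\le n/2$. We write $T[u]=u^tTu$, $e(x)=e^{2\pi ix}$ and $N_q=\prod_{p\mid q}p^{v_p(N)}$. We often use that $q^\infty$ has $O((qx)^\eps)$ divisors up to $x$. Points of the Siegel upper half-space are written $Z=U+iY$. Haar measures on $p$-adic matrices give the integral ones volume one, and densities are taken with respect to these measures. Euler products are ordered by the size of $p$.

The letters $c$, $C$, $\delta$ denote constants depending only on $k$, $n$ and the degree $r$ below. They may change between occurrences, as may $\eps>0$. Implied constants may depend on $n$, $\eps$ and the function $\phi$ below.

\section{Primitive lattices of fixed determinant}

\subsection{Functions on the genus}
For a definite orthogonal group $H$, give $[H]=H(\Q)\backslash H(\A_f)$ its invariant probability measure. Let $G=\mathrm O_n$. The lattices $L_h=\Q^n\cap h\widehat\Z^n$, for $h\in G(\A_f)$, make up the genus of $\Z^n$. For $y\in L_h$, let $\bar y\in\F_2^n$ be the reduction of $h^{-1}y$. Let $\mathcal C$ be the finite-dimensional space of functions on $[G]$ that are right invariant under the kernel of $G(\widehat\Z)\to\GL_n(\F_2)$. For $\phi\in\mathcal C$ put
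\[
p_\phi(N)=\int_{[G]}\phi(h)\sum_{\Lambda}1\,dh .
\]
Here, and in similar integrals below, $\Lambda$ runs over the primitive rank-$k$ sublattices of $L_h$ with $\det(\Lambda)^2=N$. Let $\phi^\star$ be the indicator function of $\{h:L_h\cong\Z^n\}$, scaled to have integral one. Then
\[
P_{k,n}(B)=\sum_{N\le B^2}p_{\phi^\star}(N).
\]

The theta series of degree $r$,
\[
\theta_r(Z,h)=\Big(\sum_{y\in L_h^r,\ \bar y=\nu}e\big(\tfrac14\tr(y^tyZ)\big)\Big)_{\nu\in\F_2^{n\times r}},
\]
is a modular form of weight $n/2$ for the metaplectic cover $\Gamma$ of $\Sp_{2r}(\Z)$. It transforms by a unitary representation $\rho_r$ independent of $h$, namely the Weil representation of $2\Z^n$ with the quadratic form $|y|^2/4$.

Let $\cA_r\subset\mathcal C$ be spanned by the Fourier coefficients of the components of $\theta_r$, viewed as functions of $h$, and let $\cA_0$ consist of the constants. Let $\cB_r\subset\cA_r$ consist of the Petersson products $h\mapsto\langle\theta_r(\cdot,h),f\rangle$, where $f$ is a cusp form of weight $n/2$ for $\rho_r$. We write $\phi\perp\psi$ if $\int\phi\psi=0$. As $\cA_r$ is spanned by real functions, $\mathcal C=\cA_r\oplus\cA_r^\perp$.

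\begin{lemma}\label{lem:tower}
Let $r\ge1$.
\begin{enumerate}
\item If $\phi\perp\cA_{r-1}$, then for every $m$ the Fourier coefficients of $\int\phi(h)\theta_m(Z,h)\,dh$ vanish at all matrices of rank less than $r$.
\item We have $\cA_r=\cA_{r-1}+\cB_r$.
\item We have $\phi^\star\in\cA_0$ if $n\le8$, and $\phi^\star\in\cA_1$ if $n\le11$.
\end{enumerate}
\end{lemma}

\begin{proof}
A matrix of rank less than $r$ is $\GL_m(\Z)$-equivalent to $S\oplus0$ with $S$ of size less than $r$. The corresponding coefficient of $\theta_m$ therefore lies in $\cA_{r-1}$, which gives (1). If $\phi\perp\cA_{r-1}+\cB_r$, then $\int\phi\,\theta_r$ is a cusp form by (1), and it is orthogonal to all cusp forms. So it vanishes, that is, $\phi\perp\cA_r$. This gives (2). By Kneser~\cite{Kne}, the genus has one class for $n\le8$, and the two classes $\Z^n$ and $E_8\oplus\Z^{n-8}$ for $9\le n\le11$. These two have different numbers of unit vectors, which gives (3).
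\end{proof}

\subsection{The average over the genus}
Let $\psi$ be a bounded $\GL_k(\Z_p)$-invariant function on $\Sym_k(\Z_p)$. We write $\sigma_p(N;\psi)$ for the density at $N\ne0$ of the image of $\psi(T)\,dT$ under $\det$. It does not change when $N$ is multiplied by the square of a unit. Let $\epsilon_p(T)=\prod_{i<j}(a_i,a_j)_p$ be the Hasse invariant, where $T\sim\mathrm{diag}(a_i)$ over $\Q_p$.

\begin{lemma}\label{lem:mass}
For each $p$, let $\Psi_p$ be a locally constant, right $\GL_k(\Z_p)$-invariant function on the primitive matrices in $\Z_p^{n\times k}$, equal to $1$ for almost all $p$. Let $\psi_p$ be the density of the image of $\Psi_p(x)\,dx$ under $x\mapsto x^tx$. If $x_\Lambda$ denotes a basis of $\Lambda$, then
\[
\int_{[G]}\sum_\Lambda\prod_p\Psi_p(h_p^{-1}x_\Lambda)\,dh=cN^{n/2-1}\Big(\prod_p\sigma_p(N;\psi_p)+\prod_p\sigma_p(N;\epsilon_p\psi_p)\Big).
\]
\end{lemma}

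\begin{proof}
We sort the $\Lambda$ by their Gram matrices. By Siegel's formula~\cite{Sie,Wei}, the left-hand side is
\[
cN^{(n-k-1)/2}\sum_T\frac1{\#\mathrm O(T)}\prod_p\psi_p(T),
\]
where $T$ runs over the classes of positive definite integral matrices of determinant $N$. The genus with local classes $T_p$ has mass $cN^{(k-1)/2}\prod_p\sigma_p(N;\mathbf 1_{T_p})$. A family of local classes of determinant $N$ comes from a positive definite genus exactly when $\prod_p\epsilon_p(T_p)=1$. We detect this condition by $\frac12(1+\prod_p\epsilon_p)$ and sum over all families.
\end{proof}

Write $\alpha_p$ for $\psi_p$ in the case $\Psi_p=1$. Put $\sigma_p(N)=\sigma_p(N;\alpha_p)$ and $\sigma_p^-(N)=\sigma_p(N;\epsilon_p\alpha_p)$.

\begin{lemma}\label{lem:local}
We have $|\sigma_p^-(N)|\le\sigma_p(N)\ll1$ for all $p$ and $N$. For odd $p$,
\[
\sigma_p(N)=1+\frac{\mathbf 1_{p^2\mid N}}{p}+\frac{\mathbf 1_{k=2}}{p}\Big(\frac{-N}{p}\Big)+O(p^{-2}).
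\]
Moreover, for odd $p$ we have $\sigma_p^-(N)=\sigma_p(N)$ if $p\nmid N$, and $\sigma_p^-(N)=\mathbf 1_{2\mid v_p(N)}+O(p^{-1})$ if $p\mid N$.
\end{lemma}

\begin{proof}
We first show that $\varrho_k(N)=\sigma_p(N;1)$ is bounded, uniformly in $p$. This is clear for $k=1$. If $T\not\equiv0\bmod p$, then a principal minor of size one or two is a unit. Once the corresponding rows are fixed, the Schur complement is Haar distributed. If no complement is left, then $\det$ is a submersion at $T$. So these $T$ contribute $O(1)$, by induction on $k$. The matrices $T\equiv0$ contribute $p^{-k(k-1)/2}\varrho_k(N/p^k)$, and the claim follows by induction on $v_p(N)$. The function $\alpha_2$ is bounded because $x\mapsto x^tx$ is a submersion on the compact set of primitive matrices. This settles $p=2$.

Let $p$ be odd. Write $T\sim T_0\oplus pT_1$, with $T_0$ unimodular and $T_1$ of size $j$, and let $\lambda=\big(\frac{\det T_0}p\big)$. The orthogonal group of an $m$-dimensional space over $\F_p$ of determinant $D\neq0$ has order
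\begin{equation}\label{eq:order}
2p^{m(m-1)/2}(1+\eta p^{-m/2})^{-1}\prod_{1\le i\le m/2}(1-p^{-2i}),
\end{equation}
where $\eta=0$ for odd $m$ and $\eta=\big(\frac{(-1)^{m/2}D}p\big)$ for even $m$. We count orbits using \eqref{eq:order}, Witt's theorem and Hensel's lemma. The $T$ with given $(j,\lambda)$ have volume
\[
\tfrac12\pi_j\,p^{-j(j+1)/2}\big(1+\eta_1p^{-(k-j)/2}\big),\qquad\text{and satisfy}\qquad
\alpha_p(T)=\pi_j'\big(1+\eta_2p^{-(n-k-j)/2}\big).
\]
Each $\eta_i$ is zero if the relevant dimension $k-j$ or $n-k-j$ is odd, and is a fixed sign times $\lambda$ otherwise. The factors $\pi_j,\pi'_j$ do not depend on $\lambda$. We have $\pi_j=1+O(p^{-1})$, while $\pi_0/(1-p^{-1})$, $\pi_1$ and all $\pi_j'$ are $1+O(p^{-2})$. Given $(j,\lambda)$, the matrix $T_1$ is Haar distributed.

For $p\nmid N$ only $j=0$ occurs, and the assertions follow since $n-k\ge3$. For $p\mid N$, the case $j=1$ contributes
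\[
\tfrac12\pi_1\pi_1'\sum_{\lambda=\pm1}\big(1+\eta_1p^{-(k-1)/2}\big)\big(1+\eta_2p^{-(n-k-1)/2}\big)=1+O(p^{-2})
\]
to $\sigma_p(N)$. In this case $\epsilon_p(T)=\lambda^{v_p(N)}$, and inserting a factor $\lambda$ makes the sum $O(p^{-1})$. A value $j\ge2$ occurs only if $p^j\mid N$, and contributes $O(p^{-j(j-1)/2})$. The same computation without $\alpha_p$ shows that $\varrho_2=1+O(p^{-1})$. Hence $j=2$ contributes $p^{-1}+O(p^{-2})$ to $\sigma_p(N)$ when $p^2\mid N$.
\end{proof}

The two lemmas, together with the bound $L(1,\chi)\ll\log(\mathrm{cond}\,\chi)$ when $k=2$, give
\begin{equation}\label{eq:pointwise}
p_1(N)\ll N^{n/2-1+\eps}.
\end{equation}

\subsection{Cusp forms of degree one and two}
Let $\cR_q$ be the set of characters $S\mapsto e(\tr RS)$ of $\Sym_r(\Z)$ of exact order $q$. We identify such a character with the rational symmetric matrix $R$. For primitive $x\in\widehat\Z^{n\times k}$, put $T=x^tx$ and define the Gauss sum
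\[
g_\nu(x;R)=\int_{u\in\widehat\Z^{k\times r},\ xu\equiv\nu\bmod2}e(\tr R\,T[u])\,du .
\]

\begin{lemma}\label{lem:period}
Let $\phi\in\cB_r$, where either $r=1$, $k\ge3$ and $n\ge9$, or $r=2$ and $k\ge6$. For large $X$ there are $Q\le X^C$ and numbers $\cL_\nu(R)$ such that, for all $N\in[X/2,2X]$,
\[
p_\phi(N)=N^{-r/2}\sum_\nu\sum_{q\le Q}\sum_{R\in\cR_q}\cL_\nu(R)\int_{[G]}\sum_\Lambda g_\nu(h^{-1}x_\Lambda;R)\,dh+O(1).
\]
If $k\ge2r+2$, then $\cL_\nu(R)\ll\log X$. In the remaining case $(k,r)=(3,1)$, we have $\cL_\nu(a/q)=\sum_{m\ge1}\lambda_\nu(m)e(-am/q)$ with $\sum_m|\lambda_\nu(m)|m^{1/8}\ll1$.
\end{lemma}

\begin{proof}
Write $\phi=\langle\theta_r,f\rangle$, with $f_\nu(Z)=\sum_{S>0}b_\nu(S)e(\frac14\tr SZ)$. Let $W=\Q\Lambda$ and $H=\mathrm O(W)\times\mathrm O(W^\perp)$. The determinant of $W\cap L_h$ is invariant under $h\mapsto h'h$ for $h'\in H(\A_f)$. Unfolding over the $G(\Q)$-orbits of $W$ therefore shows that, in the term of $p_\phi(N)$ belonging to $\Lambda$, we may replace $\phi(h)$ by
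\[
\phi^W(h)=\int_{[H]}\phi(h'h)\,dh'.
\]
There are $O(X^{n/2})$ lattices $\Lambda$, so it suffices to evaluate $\phi^W(h)$ up to $O(X^{-n})$.

\emph{Averaging over $\mathrm O(W^\perp)$.} Let $\theta^W$ be the part of $\theta_r$ coming from $y\in W^r$. The Siegel--Weil formula~\cite{Wei} says that, for $\dim W^\perp>2r+2$, the average over $[\mathrm O(W^\perp)]$ of a theta series on $(W^\perp)^r$ is the corresponding Siegel--Eisenstein series. Now $\theta_r$ is a finite sum of products of theta series on $W^r$ and on $(W^\perp)^r$. Hence
\begin{equation}\label{eq:SW}
\int_{[\mathrm O(W^\perp)]}\theta_r(\cdot,h'h)\,dh'=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\theta^W(\cdot,h)\big|\gamma ,
\end{equation}
where $\Gamma_\infty$ is the Siegel parabolic subgroup and $|$ is the action of weight $n/2$ for $\rho_r$. Our hypotheses give $n-k>2r+2$ unless $(k,n,r)=(6,12,2)$. In that case the Eisenstein series is holomorphic at the relevant point, and the formula persists by Kudla and Rallis~\cite{KR}. Thus \eqref{eq:SW} holds if we insert $\det(Y)^s$ before applying $\gamma$ and let $s\to0^+$.

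Let $\mathcal F$ be Minkowski's fundamental domain for $\GL_r(\Z)$, with its invariant measure $d^*Y$. The measure of $\{Y\in\mathcal F:y\le\det Y\le2y\}$ is finite and independent of $y$. Put $\Phi(Z)=(\theta^W(Z,h),f(Z))\det(Y)^{(n+k)/4}$. Pairing \eqref{eq:SW} with $f$ and unfolding gives
\begin{equation}\label{eq:unfold}
\int_{[\mathrm O(W^\perp)]}\phi(h'h)\,dh'=c\lim_{s\to0^+}\int_{\mathcal F}\Big(\int_{U\bmod1}\Phi(U+iY)\,dU\Big)\det(Y)^{\frac{n-k-2r-2}4+s}\,d^*Y .
\end{equation}
To see that the integrals converge, let $\mathrm{ht}(Z)=\max_\gamma\det\mathrm{Im}(\gamma Z)\ge\det Y$. Each non-zero component of $\theta^W$ is a component of the vector-valued theta series of $2\Lambda$, whose norm times $\det(Y)^{k/4}$ is $\Gamma$-invariant. Estimating on the Siegel fundamental domain, we get
\[
\det(Y)^{k/4}|\theta^W|\ll N^C\mathrm{ht}(Z)^{k/4},\qquad \det(Y)^{n/4}|f|\ll_K\mathrm{ht}(Z)^{-K}
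\]
for every $K$. Thus $\Phi\ll N^C\min(1,\det(Y)^{-n})$. If $n-k>2r+2$, it follows that for $y\le1$,
\begin{equation}\label{eq:tail}
\text{the range $\det Y<y$ contributes $O(N^Cy^{\delta})$ to \eqref{eq:unfold}, uniformly in $s\ge0$.}
\end{equation}
We prove \eqref{eq:tail} for $(k,n,r)=(6,12,2)$ at the end. We may now set $s=0$ and restrict to $\det Y\ge y$, where $y^{-1}$ is a sufficiently large fixed power of $X$.

\emph{Averaging over $\mathrm O(W)$.} As $f$ is cuspidal, the integral over $U$ involves only the coefficients of $\theta^W_\nu$ at matrices $S>0$. Put $x=h^{-1}x_\Lambda$ and $T=x^tx$. By Siegel's formula, the average of such a coefficient over $[\mathrm O(W)]$ is
\[
cN^{-r/2}\det(S)^{(k-r-1)/2}\prod_p\beta_p(S).
\]
Here $\beta_p$ is the density of the image under $u\mapsto T[u]$ of Haar measure on $\Z_p^{k\times r}$, restricted by $xu\equiv\nu\bmod 2$ if $p=2$. We claim that
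\begin{equation}\label{eq:singular}
\prod_p\beta_p(S)=\sum_{q\le Q}A_q+O\big((N\det S)^CQ^{-1/2}\big),\qquad A_q=\sum_{R\in\cR_q}g_\nu(x;R)e(-\tr RS).
\end{equation}

The $A_q$ factor over the primes. The sum of the local factors for $q=1,p,\dots,p^j$ is the mean of $\beta_p$ over $S+p^j\Sym_r(\Z_p)$. Since $\beta_p(S[g])=\beta_p(S)$ for $g\in\GL_r(\Z_p)$ with $g\equiv1\bmod2$, this mean equals $\beta_p(S)$ once $j>v_p(16\det S)$. So only $q=q_1q_2$ occur, where $q_1\mid(2N\det S)^C$ and $q_2$ is squarefree and coprime to $2N\det S$. The factor at $p\mid q_2$ is $\beta_p-1$. By \eqref{eq:order}, this is $O(p^{-2})$ if $k-r\ge3$, and equals $\big(\frac{-NS}p\big)p^{-1}$ if $(k,r)=(3,1)$. The last character is non-principal, so its sums over squarefree $q_2\le t$ are $O((NS)^Ct^{1/2})$. In both cases \eqref{eq:singular} follows, on bounding $|A_{q_1}|$ by $q_1^3$.

We have $b_\nu(S)\ll\det(S)^{n/4}$ and $\tr SY\ge r\det(SY)^{1/r}$. Hence the remainder in \eqref{eq:singular} contributes $O((N/y)^CQ^{-1/2})$ to $\phi^W(h)$. This is $O(X^{-n})$ if $Q$ is a large power of $X$. We obtain the asserted formula, with
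\[
\cL_\nu(R)=c\int_{\substack{Y\in\mathcal F\\ \det Y\ge y}}\sum_{S>0}\overline{b_\nu(S)}\det(S)^{\frac{k-r-1}2}e(-\tr RS)e^{-\pi\tr SY}\det(Y)^{\frac{n-r-1}2}d^*Y .
\]

\emph{Bounding $\cL_\nu(R)$.} Let $k\ge2r+2$. The function $U\mapsto\det(Y-iU)^{-k/2}$ is integrable over $\Sym_r(\R)$. By Siegel's gamma integral, its Fourier transform at $S/4$, for $S>0$, is $c\det(S)^{(k-r-1)/2}e^{-\pi\tr(SY)/2}$. So the sum over $S$ equals
\[
c\int_{\Sym_r(\R)}\det(Y-iU)^{-k/2}\,\overline{f_\nu(U+4R+iY)}\,dU\ll\det(Y)^{\frac{r+1-k}2-\frac n4}\min(1,\det(Y)^{-n}).
\]
The integrand of $\cL_\nu(R)$ is then $\ll\det(Y)^{(n-2k)/4}\min(1,\det(Y)^{-n})$. Since $n\ge2k$, this gives $\cL_\nu(R)\ll\log X$.

If $(k,r)=(3,1)$, then $\cL_\nu$ has the stated form with $\lambda_\nu(m)\ll|b_\nu(m)|m^{(3-n)/2}$. Hecke's bound $\sum_{m\le t}|b_\nu(m)|^2\ll t^{n/2}$ gives $\sum_{t<m\le2t}|\lambda_\nu(m)|\ll t^{2-n/4}$. This suffices, as $n\ge9$.

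\emph{Proof of \eqref{eq:tail} for $(k,n,r)=(6,12,2)$.} We use Margulis's thickening argument. With $j$ the usual automorphy factor, put
\[
F(g)=(\theta^W(gi),f(gi))\,j(g,i)^{-3}\,\overline{j(g,i)}^{\,-6},\qquad g\in\Sp_4(\R).
\]
This function is left invariant under a principal congruence subgroup $\Gamma'$ of level $O(N)$. It transforms on the right by a non-trivial character of $\mathrm U(2)$, so it has mean zero. Its right derivatives of any fixed order are $O(N^C)$, by the argument used for $\Phi$.

Unitary representations of $\Sp_4(\R)$ without invariant vectors have uniformly decaying matrix coefficients~\cite{Oh}. So there is a Sobolev norm $\mathcal S$ such that, for $F_1$ of mean zero and uniformly in $\Gamma'$,
\[
\int_{\Gamma'\backslash\Sp_4(\R)}F_1(ga)F_2(g)\,dg\ll\|a\|^{-\delta}\mathcal S(F_1)\mathcal S(F_2).
\]
Let $\mathsf n(U)$ be the translation by $U$, and $\mathsf m(A)=\mathrm{diag}(A,A^{-t})$. We take $a=\mathsf m(y^{1/4}I)$ and $F_1=F(\,\cdot\,\mathsf m(A))$, with $A\in\mathrm{SL}_2(\R)$. For $F_2$ we take the periodisation of $\mathsf n(U)b\mapsto\psi_1(U)\psi_2(b)$. Here $\psi_1$ is a fixed smooth compactly supported function whose integral translates sum to $1$. The function $\psi_2$ is a bump of mass one and radius $\eta$ around the identity of the opposite parabolic subgroup. As $a^{-1}ba$ stays within $O(\eta)$ of the identity, we get
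\[
\int_{U\bmod1}\Phi(U+iy^{1/2}AA^t)\,dU\ll(N\|A\|)^C(\eta+\eta^{-C}y^{\delta}).
\]
We choose $\eta$ to be a small power of $y$, and use this bound when $\|A\|$ is at most a still smaller power of $1/y$. The remaining reduced $A$ have measure $O(y^{\delta})$, and for them we use $\Phi\ll N^C$. This proves \eqref{eq:tail}.
\end{proof}

\section{Bounded-height asymptotics}

For a unimodular lattice $L$ of rank $n$, let
\[
\Xi_k(L,s)=\prod_{j=0}^{k-1}\xi(2s-j)\sum_{\Lambda}\det(\Lambda)^{-2s},
\]
the sum running over all primitive rank-$k$ sublattices of $L$. This is the completed Koecher zeta function. We use the following facts, which are valid because $n\ge2k$.

\begin{lemma}[{Maass~\cite{Maa}, Arakawa~\cite{Ara}; see also \cite[Proposition~3.7]{Nag}}]\label{lem:koecher}
The function $\Xi_k(L,s)$ is meromorphic, invariant under $s\mapsto n/2-s$, and bounded in vertical strips away from its poles. The poles are simple and lie among $j/2$ and $(n-j)/2$, for $0\le j<k$. The residues at $n/2$ and $(n-1)/2$ are
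\[
\tfrac12\xi(2)\cdots\xi(k)\qquad\text{and}\qquad\tfrac12\xi(2)\cdots\xi(k-1)\,\Xi_1(L,k/2).
\]
\end{lemma}

Put $E_\phi(s)=\sum_Np_\phi(N)N^{-s}$. Let $\mathcal M_\phi(X)$ be the sum of the residues of $E_\phi(s)X^s/s$ at $n/2$ and $(n-1)/2$. It is linear in $\phi$, and Lemma~\ref{lem:koecher} gives
\[
\mathcal M_{\phi^\star}(B^2)=c_{k,n}B^n+c'_{k,n}B^{n-1}.
\]
Set $\kappa=1$ if $k\ge3$, and $\kappa=3/4$ if $k=2$. Our main lemma is the following.

\begin{lemma}\label{lem:main}
The estimate
\[
\sum_{N\le X}p_\phi(N)=\mathcal M_\phi(X)+O(X^{n/2-\kappa+\eps})
\]
holds in each of the following cases.
\begin{enumerate}
\item The function $\phi$ is constant.
\item We have $\phi\in\cB_1$, $k\ge3$ and $n\ge9$.
\item We have $\phi\in\cB_2$ and $k\ge6$.
\item We have $n\ge9$ and $\phi\perp\cA_{r-1}$, where $r=1$ and $k=2$, or $r=2$ and $n\ge2k+2$, or $r=3$ and $k\ge6$.
\end{enumerate}
\end{lemma}

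In Section~\ref{sec:smooth} we reduce the first three cases to bounds for weighted sums, and estimate the character sums that arise. Case (1) is treated in Section~\ref{sec:const}, cases (2) and (3) in Section~\ref{sec:cusp}, and case (4) in Section~\ref{sec:rest}.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:two}]
By duality we may take $k\le n/2$. We decompose $\phi^\star$ using Lemma~\ref{lem:tower}. If $n\le8$, then $\phi^\star$ is constant. Let $n\ge9$. If $k=2$, we use $\mathcal C=\cA_0+\cA_0^\perp$. If $k\ge3$ and $n\le11$, we use $\phi^\star\in\cA_0+\cB_1$. If $k\ge3$ and $n\ge2k+2$, we use $\mathcal C=\cA_0+\cB_1+\cA_1^\perp$. In all other cases $12\le n\le2k+1$, so that $k\ge6$, and we use $\mathcal C=\cA_0+\cB_1+\cB_2+\cA_2^\perp$. Lemma~\ref{lem:main} applies to every summand, and gives both asymptotic formulae.

Finally, $P_{k,n}(B)$ is constant for $\sqrt N\le B<\sqrt{N+1}$, while the sum of the main terms increases by $\gg B^{n-2}$ over this interval. So the remainder is not $o(B^{n-2})$.
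\end{proof}

\subsection{Smoothing and character sums}\label{sec:smooth}
Fix $\eps>0$ and an integer $J>(n+1)/\eps$. Choose $\omega\in C_c^\infty(-1,1)$ with $\int\omega=1$ and $\int\omega(u)u^j\,du=0$ for $1\le j\le J$. For $t>0$ put
\[
V(t)=\int\omega(u)\mathbf 1_{t\le X+uX^{1-\eps}}\,du,\qquad w(t)=\mathbf 1_{t\le X}-V(t).
\]
For large $X$, the function $w$ is supported in $[X/2,2X]$ and has total variation $O(1)$. We call a function $g$ \emph{flat} if $g^{(j)}\ll_jX^{-j}$ on this interval for all $j\ge0$. Taylor's theorem gives
\begin{equation}\label{eq:moments}
\int w(t)g(t)\,dt\ll X^{-n}\qquad\text{for flat $g$.}
\end{equation}

The Mellin transform of $V$ is $s^{-1}\int\omega(u)(X+uX^{1-\eps})^sdu$. In our strip it is $\ll_KX^{\Re s}(1+|s|X^{-\eps})^{-K}$, and by \eqref{eq:moments} it equals $X^s/s+O(1)$ at $s=n/2$ and $s=(n-1)/2$. By Lemma~\ref{lem:koecher} and the Phragm\'en--Lindel\"of principle, $E_\phi$ has polynomial growth for $\Re s\ge n/2-1+\eps$. Here we use that the factors $\zeta(2s-j)$ are in their region of absolute convergence. Moving the contour to this line gives
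\[
\sum_Np_\phi(N)V(N)=\mathcal M_\phi(X)+O(X^{n/2-1+C\eps}).
\]
So in cases (1)--(3) it is enough to prove that
\begin{equation}\label{eq:goal}
\sum_Nw(N)p_\phi(N)\ll X^{n/2-\kappa+\eps}.
\end{equation}

Let $q$ be even. We call a function $F(N)$ \emph{$q$-local} if it depends only on $v_p(N)$ and on the square class of $N$ in $\Q_p$, for the primes $p\mid q$.

\begin{lemma}\label{lem:char}
There are numbers $\mathfrak M(q)\ge1$, depending on $X$ and satisfying $\sum_{q\le Q}\mathfrak M(q)^2\ll Q(QX)^\eps$ for all $Q\ge1$, with the following property. If $F$ is $q$-local, $g$ is flat and $(d,q)=1$, then
\[
\sum_{d^2\mid N}w(N)g(N)F(N)\ll(qX)^\eps\times
\begin{cases}\rad(q)^{1/2}&\text{if }|F|\le1,\\ X^{1/2}\mathfrak M(q)&\text{if }|F(N)|\le N_q^{1/2}.\end{cases}
\]
\end{lemma}

\begin{proof}
Write $N=N_qd^2m$ with $(m,q)=1$, and fix $N_q$. As a function of $m$, $F$ is a combination of $O(q^\eps)$ real characters modulo $8\rad(q)$, with coefficients bounded by its supremum. We pass to primitive characters $\chi$ by M\"obius inversion. This leaves $O((qX)^\eps)$ sums $\sum_m\chi(m)w(\ell m)g(\ell m)$, with $\ell\ge N_q$. If $\chi$ is trivial, such a sum is $O(1)$ by \eqref{eq:moments}. Otherwise partial summation bounds it by
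\[
\max_{x\le2X/N_q}\Big|\sum_{m\le x}\chi(m)\Big|\le\Big(\frac{2X}{N_q}\Big)^{1/2}\mathfrak m(\chi),\qquad
\mathfrak m(\chi)=\max_{1\le x\le2X}x^{-1/2}\Big|\sum_{m\le x}\chi(m)\Big|.
\]
The first bound of the lemma follows from the P\'olya--Vinogradov inequality. The second holds with $\mathfrak M(q)=1+\max\mathfrak m(\chi)$, over the non-trivial real primitive $\chi$ of conductor dividing $8q$.

Heath-Brown's large sieve~\cite[Corollary~2]{HB} gives, for $|a_m|\le1$,
\[
\sum_{\mathrm{cond}\,\chi\le Q}\Big|\sum_{m\le x}a_m\chi(m)\Big|^2\ll(Qx)^\eps(Q+x)x .
\]
For $x\le Q$ we apply this in dyadic ranges, detecting the endpoint of the sum by additive characters. For $x>Q$ we use P\'olya--Vinogradov. This gives $\sum_{\mathrm{cond}\,\chi\le Q}\mathfrak m(\chi)^2\ll Q(QX)^\eps$. Each $\chi$ occurs for $O(Q/\mathrm{cond}\,\chi)$ values of $q\le Q$, and the bound for $\mathfrak M$ follows.
\end{proof}

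\subsection{The contribution of the constant function}\label{sec:const}
By Lemma~\ref{lem:mass}, we have to show that
\begin{equation}\label{eq:twoprod}
\sum_Nw(N)g(N)\prod_p\sigma_p(N)\ll X^{1-\kappa+\eps},\qquad\sum_Nw(N)g(N)\prod_p\sigma^-_p(N)\ll X^{\eps},
\end{equation}
where $g(t)=(t/X)^{n/2-1}$.

Let $k\ge3$ and let $q$ be even. Multiplying out the formula of Lemma~\ref{lem:local} gives
\begin{equation}\label{eq:expand}
\prod_{p\nmid q}\sigma_p(N)=\sum_{d,\ell}\frac{\mathbf 1_{d^2\mid N}}{d}F_\ell(N).
\end{equation}
Here $d$ and $\ell$ are squarefree, coprime to each other and to $q$, and $F_\ell$ is $2\ell$-local with $F_\ell\ll\ell^{-2+\eps}$. We take $q=2$ and apply Lemma~\ref{lem:char} to $\sigma_2F_\ell$. The first sum in \eqref{eq:twoprod} is then
\[
\ll X^\eps\sum_{d\le\sqrt{2X}}d^{-1}\sum_\ell\ell^{-3/2+\eps}\ll X^\eps .
\]

Let $k=2$. For $D=-4N$ we use Zagier's $L$-function
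\[
L(s,D)=\frac{\zeta(2s)}{\zeta(s)}\sum_{m\ge1}\frac{\#\{b\bmod2m:b^2\equiv D\bmod4m\}}{m^s}=\sum_{m\ge1}\frac{\lambda_m(D)}{m^s}.
\]
By \cite[Proposition~3]{Zag}, it is entire and $(|D|/\pi)^{s/2}\Gamma(\frac{s+1}2)L(s,D)$ is invariant under $s\mapsto1-s$. The approximate functional equation gives
\[
L(1,D)=\sum_m\frac{\lambda_m(D)}mV_0\big(m/\sqrt{|D|}\big),
\]
for a fixed function $V_0$ with $t^jV_0^{(j)}(t)\ll_{j,K}(1+t)^{-K}$. The coefficient $\lambda_m(-4N)$ is $2m$-local. It is $O(m^\eps m_1)$ if $m=m_1^2m_2$ with $m_2$ squarefree.

At $s=1$, the Euler factor of $L(s,-4N)$ at an odd prime is $1+p^{-1}\mathbf 1_{p^2\mid N}+p^{-1}\big(\frac{-N}p\big)+O(p^{-2})$. The factor at $2$ is at least $2/3$. By Lemma~\ref{lem:local}, we therefore have $\prod_p\sigma_p(N)=L(1,-4N)\sum_\ell F_\ell(N)$, with $F_\ell$ as before. The terms with $m>X^{1/2+\eps}$ are negligible, and $t\mapsto V_0(m/\sqrt{4t})$ is flat. So Lemma~\ref{lem:char} bounds the first sum in \eqref{eq:twoprod} by
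\[
X^\eps\sum_{m_1^2m_2\le X^{1/2+\eps}}\frac{m_1(m_1m_2)^{1/2}}{m_1^2m_2}\ll X^{1/4+\eps}.
\]

We turn to the second sum, for any $k\ge2$. Write $N=am^2$ with $a$ squarefree. The factor $\sigma^-_p(am^2)$ depends only on $a$ and $v_p(m)$. Hence $\prod_p\sigma_p^-(am^2)=\sum_{d\mid m}u_a(d)$, where
\[
u_a(d)=\prod_{p\nmid d}\sigma^-_p(a)\prod_{p^v\|d}\big(\sigma_p^-(ap^{2v})-\sigma_p^-(ap^{2v-2})\big).
\]
By Lemma~\ref{lem:local}, the factors at $p\mid ad$ are $O(p^{-1})$, and the product of the others is $O((ad)^\eps)$. Thus $u_a(d)\ll(ad)^\eps/\rad(ad)$. Comparing with an integral and using \eqref{eq:moments}, we have $\sum_mw(ad^2m^2)g(ad^2m^2)\ll1$. The second sum is therefore
\[
\ll X^\eps\sum_{ad^2\le2X}\rad(ad)^{-1}\ll X^\eps .
\]
This proves case (1) of Lemma~\ref{lem:main}.

\subsection{The contribution of degrees one and two}\label{sec:cusp}
We first bound the Gauss sums. Let $R\in\cR_q$. Let $q_1,\dots,q_r$ be the denominators of the elementary divisors of $2R$, so that $q_j\mid q$, and put $\mathfrak d(R)=q_1\cdots q_r$. Let $d_1,\dots,d_k$ be the elementary divisors of $T$, whose product is $N$. If the domain of integration in $g_\nu$ is non-empty, we write $u=u_0+2v$ and apply Weyl differencing. This gives
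\begin{equation}\label{eq:gauss}
|g_\nu(x;R)|^2\le\mathrm{vol}\{v\in\widehat\Z^{k\times r}:8TvR\text{ is integral}\}=\prod_{i,j}\frac{(4d_i,q_j)}{q_j}\ll\mathfrak d(R)^{-k}N_q^{r}.
\end{equation}
The same bound holds prime by prime, with implied constant $1$ at odd primes.

Suppose that $r=2$ and $k\ge6$. The series $\sum_R\mathfrak d(R)^{-s}$ converges for $s>3$, since it controls the absolute convergence of the Siegel--Eisenstein series of degree two. Also $\mathfrak d(R)\le q^2$, and $\sum_{N\le2X}N_q\ll X(qX)^\eps$. Lemma~\ref{lem:period}, \eqref{eq:pointwise} and \eqref{eq:gauss} now give
\[
\sum_{X/2\le N\le2X}|p_\phi(N)|\ll X+X^{n/2-2+\eps}\sum_{q\le Q}\sum_{R\in\cR_q}\mathfrak d(R)^{-3}\sum_{N\le2X}N_q\ll X^{n/2-1+\eps}.
\]
This proves \eqref{eq:goal} in case (3).

Suppose next that $r=1$ and $k\ge3$. For $q\le Q$ and $(a,q)=1$, put
\[
\Sigma_\nu(a/q)=\sum_Nw(N)N^{-1/2}\int_{[G]}\sum_\Lambda g_\nu(h^{-1}x_\Lambda;a/q)\,dh .
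\]
We apply Lemma~\ref{lem:mass} to the local factors of $g_\nu$. By \eqref{eq:gauss} and Lemma~\ref{lem:local},
\[
\Sigma_\nu(a/q)=\sum_Nw(N)N^{(n-3)/2}\Big(F^+(N)\prod_{p\nmid2q}\sigma_p(N)+F^-(N)\prod_{p\nmid2q}\sigma^-_p(N)\Big),
\]
where the functions $F^\pm$ are $2q$-local and satisfy $F^\pm(N)\ll q^{-k/2+\eps}N_{2q}^{1/2}$.

For the first product we use \eqref{eq:expand} and the second bound of Lemma~\ref{lem:char}. The second product is $O(X^\eps/b)$ if $N=N_{2q}bm^2$ with $b$ squarefree. There are at most $(2X/bN_{2q})^{1/2}$ choices for $m$, so we may estimate this part trivially. The outcome is
\begin{equation}\label{eq:sigma}
\Sigma_\nu(a/q)\ll X^{n/2-1+\eps}q^{-k/2}\mathfrak E(q),\qquad\mathfrak E(q)=\sum_{\ell\ge1}\ell^{-2+\eps}\mathfrak M(2q\ell).
\end{equation}
By Minkowski's inequality, $\sum_{q\le Q'}\mathfrak E(q)^2\ll Q'X^\eps$ for all $Q'\le Q$. Lemma~\ref{lem:period} reduces \eqref{eq:goal} to a bound for
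\begin{equation}\label{eq:last}
\sum_{q\le Q}\ \sum_{\substack{a\bmod q\\(a,q)=1}}\cL_\nu(a/q)\Sigma_\nu(a/q).
\end{equation}
If $k\ge4$, this is $\ll X^{n/2-1+\eps}\sum_{q\le Q}\mathfrak E(q)/q\ll X^{n/2-1+\eps}$, as required.

If $k=3$, we need cancellation in $a$. The substitution $u\mapsto tu$, with $t\in\widehat\Z^\times$, shows that $\Sigma_\nu(a/q)$ is unchanged when $a$ is multiplied by the square of a unit. It is thus a combination of $O(q^\eps)$ characters $\chi(a)$ modulo $q$, with coefficients obeying \eqref{eq:sigma}. We have $|\sum_a\chi(a)e(-am/q)|^2\le q\,(q,m)$. This follows from Parseval's identity, since the left-hand side depends on $m$ only through $(q,m)$. Hence \eqref{eq:last} is
\[
\ll X^{n/2-1+\eps}\sum_m|\lambda_\nu(m)|\sum_{q\le Q}\frac{(q,m)^{1/2}\mathfrak E(q)}q\ll X^{n/2-1+\eps}\sum_m|\lambda_\nu(m)|m^\eps\ll X^{n/2-1+\eps},
\]
where we used Cauchy's inequality in dyadic ranges of $q$. This proves case (2).

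\subsection{Bounds for the remaining contribution}\label{sec:rest}
We now include imprimitive sublattices. Define $z_\phi(N)$ by
\[
\sum_Nz_\phi(N)N^{-s}=E_\phi(s)\prod_{j=0}^{k-1}\zeta(2s-j).
\]
Then $z_\phi(N)=\sum_Ta(T)/\#\mathrm O(T)$, summed over the classes of determinant $N$, where
\[
a(T)=\int_{[G]}\phi(h)\,\#\{y\in L_h^k:y^ty=T\}\,dh .
\]

\begin{lemma}\label{lem:L2}
Let $1\le r\le k$ and $n>k+r+1$, and let $\phi\perp\cA_{r-1}$. Put $\tau=\frac r2\min\big\{1,\frac{n-r-1}{2k}\big\}$. Then
\[
\sum_{X<N\le2X}|z_\phi(N)|\ll X^{n/2-\tau+\eps},\qquad
\sum_{|N-X|\ll X^{1-1/k}}|z_\phi(N)|\ll X^{n/2-\tau-1/(2k)+\eps}.
\]
\end{lemma}

\begin{proof}
Let $F(Z)=\int\phi(h)\theta_k(Z,h)\,dh$, so that $\sum_\nu F_\nu(Z)=\sum_Ta(T)e(\frac14\tr TZ)$.

\emph{A majorant.} Equip the symplectic lattice $\Z^{2k}$ with the quadratic form $(u,v)\mapsto Y[u]+Y^{-1}[Uu+v]$, and write $\det_Z$ for the resulting determinant of a sublattice. Put
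\[
\mathcal E(Z)=\sum_M{\det}_Z(M)^{-n},
\]
where $M$ runs over the primitive isotropic sublattices of rank $k-r$. This Eisenstein series of Klingen type converges for $n>k+r+1$, by Godement's criterion. We claim that
\begin{equation}\label{eq:major}
\det(Y)^{n/2}|F(Z)|^2\ll\mathcal E(Z).
\end{equation}
Both sides are $\Sp_{2k}(\Z)$-invariant, so we may take $Z$ reduced. Then $Y$ is comparable to its diagonal $1\ll y_1\le\dots\le y_k$. By Lemma~\ref{lem:tower}, every $T$ occurring in $F$ has at least $r$ non-zero diagonal entries, so $F\ll e^{-\delta y_r}$. The left-hand side of \eqref{eq:major} is thus $\ll(y_{r+1}\cdots y_k)^{n/2}$. This is the size of the term of $\mathcal E$ for which $M$ is spanned by $(0,e_{r+1}),\dots,(0,e_k)$.

\emph{Its constant term.} To $M$ we attach $M_0=\{v:(0,v)\in M\}$ and the annihilator $M_1\subset\Z^k$ of all first components $u$ occurring in $M$. Then $M_0\subset M_1$, and their ranks are $m$ and $m+r$ for some $0\le m\le k-r$. Fix $M_0$ and $M_1$, let $d_0$ and $d_1$ be their determinants with respect to $Y^{-1}$, and put $i=k-r-m$.

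After a change of basis, $M_0$ and $M_1$ are spanned by the last $m$ and $m+r$ basis vectors. The corresponding $M$ are parametrised by the rational $(i+r)\times i$ matrices $R$ with symmetric upper block, and
\[
{\det}_Z(M)=\iota(R)\,d_0\det\big(Y_i+Y_{i+r}^{-1}[U'+R]\big)^{1/2}.
\]
Here $Y_j$ is the upper left $j\times j$ block of $Y$, $U'$ is the upper left $(i+r)\times i$ block of $U$, and the index $\iota(R)$ depends only on $R\bmod1$. The integral over $U\bmod1$ unfolds to one over all real $U'$.

Write $Y_{i+r}=A^tA$, where $A$ is upper triangular with diagonal blocks $A_1$, $A_2$ of sizes $i$, $r$. The substitution $U'=A^tU''A_1$ has Jacobian $\det(A_1)^{i+r+1}\det(A_2)^i$. Moreover $\det A_1=d_1\det(Y)^{1/2}$ and $\det A_2=d_0/d_1$. So the pair $(M_0,M_1)$ contributes a constant multiple of
\[
\det(Y)^{-(n-k-1+m)/2}\,d_1^{-(n-r-1)}\,d_0^{-(n-k+r+m)}
\]
to $\int\mathcal E\,dU$. The constant depends only on $k,n,r,m$, and is finite because $\mathcal E$ converges.

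Now let $1\le t_1\le\dots\le t_k$ with $t_1\cdots t_k\asymp X$, and take $Y^{-1}=\mathrm{diag}(t_1,\dots,t_k)$. By the Cauchy--Binet formula, a sublattice of $\Z^k$ of rank $j$ has $Y^{-1}$-determinant at least $(t_1\cdots t_j)^{1/2}$ times its Euclidean determinant. Both $n-r-1$ and $n-k+r+m$ exceed $k$, so the sums over $M_0$ and $M_1$ converge by \eqref{eq:schmidt}. Parseval's identity and \eqref{eq:major} give
\begin{equation}\label{eq:parseval}
\sum_T|a(T)|^2e^{-\pi\tr TY}\ll\max_{0\le m\le k-r}X^{n-(k+1-m)/2}(t_1\cdots t_{r+m})^{-(n-r-1)/2}.
\end{equation}

\emph{Summing over classes.} The classes with $\det T\asymp X$ have Minkowski reduced representatives in $O(X^\eps)$ boxes $T_{jj}\asymp t_j$. Put $\Delta=\prod_{j<l}(t_j/t_l)^{1/2}$. A box contains $\ll\prod_jt_j^{k+1-j}\asymp X^{(k+1)/2}\Delta$ reduced matrices. For each of them, the unipotent upper triangular matrices $g$ with $|g_{jl}|\le(t_l/t_j)^{1/2}$ give $\gg\Delta^{-1}$ equivalent matrices $T[g]$ with $\tr T[g]Y\ll1$. By \eqref{eq:parseval} and Cauchy's inequality, the sum of $|a(T)|$ over the classes in the box is
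\begin{equation}\label{eq:box}
\ll X^{n/2}\max_{0\le m\le k-r}\Delta\,X^{m/4}(t_1\cdots t_{r+m})^{-(n-r-1)/4}.
\end{equation}

For each $m$ this is a monomial in the $t_j$. It is therefore largest at a vertex, where $t_1=\dots=t_j=1$ and $t_{j+1}=\dots=t_k\asymp X^{1/(k-j)}$ for some $0\le j<k$. There it is $\asymp X^{n/2-\tau'}$, with
\[
\tau'=\frac j2-\frac m4+\frac{\max\{r+m-j,0\}(n-r-1)}{4(k-j)}.
\]
Recall that $n-r-1>k$. If $j\ge r$, then $\tau'\ge(j+r)/4\ge r/2\ge\tau$. If $j<r$, then $\tau'\ge j/2+(r-j)(n-r-1)/(4k)\ge\tau$. This proves the first bound.

For the second bound, fix all entries of $T$ except $T_{kk}$. Then $\det T$ is linear in $T_{kk}$ with slope $\asymp X/t_k$, and $t_k\gg X^{1/k}$. So the condition $|\det T-X|\ll X^{1-1/k}$ leaves $O(t_kX^{-1/k})$ values of $T_{kk}$. Cauchy's inequality therefore gains a factor $X^{-1/(2k)}$ over \eqref{eq:box}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main} in case (4)]
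We have $n-k\ge5$ and $r\le\min\{3,k\}$, so Lemma~\ref{lem:L2} applies. If $r=1$ and $k=2$, then $\tau=1/2$. If $r=2$ and $n\ge2k+2$, then $\tau\ge1-1/(2k)$. If $r=3$ and $k\ge6$, then $n\ge12$ and $\tau\ge3(n-4)/(2n)\ge1$. In all cases $\tau+1/(2k)\ge\kappa$.

The series $D(s)=\sum_Nz_\phi(N)N^{-s}$ converges absolutely at $\beta=n/2-\tau+\eps$, and $\beta>n/4+1/(4k)$. By Lemma~\ref{lem:koecher}, it has a functional equation under $s\mapsto n/2-s$, with gamma factor $\prod_{j<k}\Gamma(s-j/2)$. For such a series, the theorem of Chandrasekharan and Narasimhan~\cite[Theorem~4.1]{CN}, with their parameter $\eta=1/(2k)$, states that
\[
\sum_{N\le X}z_\phi(N)=\sum\operatorname{Res}\frac{D(s)X^s}s+O\Big(X^{\beta-1/(2k)}+\sum_{X<N\le X+O(X^{1-1/k})}|z_\phi(N)|\Big).
\]
By Lemma~\ref{lem:L2}, the remainder is $O(X^{n/2-\kappa+\eps})$. The residues other than those at $n/2$ and $(n-1)/2$ are of no larger order.

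Finally, $p_\phi(N)=\sum_{d^2\mid N}\mu_k(d)z_\phi(N/d^2)$, where $\sum_d\mu_k(d)d^{-2s}=\prod_{j<k}\zeta(2s-j)^{-1}$. Here $\mu_k(d)\ll d^{k-1+\eps}$, so $\sum_d|\mu_k(d)|d^{-n+2\kappa}$ converges. Summing the asymptotic formula for $z_\phi$ at $X/d^2$ against $\mu_k(d)$ gives $\mathcal M_\phi(X)+O(X^{n/2-\kappa+\eps})$.
\end{proof}

\end{document}
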